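\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Val}{\textnormal{\textsc{value}}}
\newcommand{\Ent}{\textnormal{\textsc{enter}}}
\newcommand{\Lea}{\textnormal{\textsc{leave}}}
\DeclareMathOperator{\addr}{addr}

\title{Shared Memory Simulation with Constant Slowdown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem that gave rise to multiple-choice balls-into-bins
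algorithms: simulating an $n$-processor PRAM on a distributed memory machine
(DMM), whose $n$ memory modules each serve one request at a time. The best known
slowdown, for exclusive as well as concurrent access, is
$\BO(\log\log\log n\,\log^* n)$. It was obtained in 1995 by Czumaj, Meyer auf
der Heide, and Stemann, who also proved a nearly matching lower bound for a class
containing all simulations then known.

We show that for the EREW PRAM the slowdown is constant. Any $T$ steps of an
$n$-processor EREW PRAM, with $T$ and the memory size polynomial in $n$, can be
simulated on an $n$-processor DMM in time $\BO(T+\log n)$ with high probability.
The simulation needs no parallel slackness, no preprocessing, and no idealized
hash functions. It begins a step before the previous ones are complete and
repairs the resulting errors while it continues. The main difficulty is that
erroneous accesses depend on the simulation's own random choices. We give a
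memory organization under which the repairs keep up regardless of these
dependencies.
\end{abstract}

\section{Introduction}

Parallel algorithms are easiest to design for a machine in which every processor
reaches every memory cell in unit time. Large machines are not built this way.
Their memory is divided into modules, and a module handles one request at a time.
It is a basic question of parallel computing how much speed must be given up in
order to make $n$ modules look like a single memory to $n$ processors.

This is a load balancing problem, with requests as balls and modules as bins. If
cells are hashed to modules, some module receives $\Theta(\log n/\log\log n)$ of
the $n$ requests of a step. Karp, Luby, and Meyer auf der Heide~\cite{klm}
discovered the power of two choices when they improved on this bound. For the
abstract parallel balls-into-bins problem~\cite{acmr}, Lenzen and
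Wattenhofer~\cite{lw} later identified the cost of coordination. With anonymous
bins, $\BO(n)$ messages, and polylogarithmically many messages per node, constant
load takes $(1\pm o(1))\log^* n$ rounds. Their algorithms let the last few balls
try many fresh bins. A memory request has no such freedom, since it must go where
its cell is stored, and storing many copies makes writing expensive. Accordingly,
the best slowdown for shared memory has remained at
$\BO(\log\log\log n\,\log^* n)$~\cite{cms95,cms00}.

In this work, we reduce the slowdown to a constant for the exclusive-read
exclusive-write (EREW) PRAM. We prove that $T$ steps of an $n$-processor EREW PRAM
can be simulated on an $n$-processor distributed memory machine (DMM) in time
$\BO(T+\log n)$ with high probability (Theorem~\ref{thm:main}). An EREW PRAM needs
$\Omega(\log n)$ steps even to compute the OR of $n$ bits~\cite{cdr}, so the
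additive term is absorbed for essentially all algorithms of interest. These
algorithms thus run on distributed memory with the same number of processors and
the same asymptotic running time.

The bounds quoted above all measure the time until the \emph{last} request of a
batch is served. We do not wait for it. Our simulation opens the next step as soon
as little work is outstanding. A processor may then read a cell before a delayed
processor has written it, and compute on with a wrong value. Exclusive access
ensures that an error grows by at most a factor of three per simulated step. We
therefore give an unfinished task that is $a$ steps old the weight $\lambda^a$,
for a large constant $\lambda$, and let older tasks take precedence. If every
round completes a constant fraction of the total weight, then constantly many
rounds pay for one more step.

The obstacle is that hashing only balances addresses that are independent of the
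hash function. Wrong addresses are caused by collisions, so they are not
independent of it, and the wrong accesses must still be undone. We make no
assumption at all on these addresses. Instead, we rely on three observations.
First, a wrong access never needs to be \emph{started}, so the hash function,
which we use only for starting accesses, has to work for the correct addresses
only. Second, every access that does start can be recorded at fresh random
locations, where it can be undone quickly whatever its address is. Third, wrong
accesses may now move cells to locations that are bad for a later correct step,
but each wrong access can harm only one such step. The total damage is therefore
linear in $T$.

\section{Related Work}

Mehlhorn and Vishkin~\cite{mv} introduced hashing for the simulation of shared
memory. With a single hash function, a simulation can preserve the total work if
the PRAM has a factor of $\log n$ more processors than the simulating machine.
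Such \emph{parallel slackness} is a central ingredient of Valiant's
bulk-synchronous model~\cite{valiant}. Upfal and Wigderson~\cite{uw} gave a
deterministic simulation which keeps time-stamped copies of every cell, places
them according to an expander, and accesses a majority of them. We use their
majority technique throughout.

A series of papers reduced the slowdown by means of several hash
functions~\cite{klm,dm,mss,cms95,cms00}; see Table~\ref{tab}. Related results are
known for optical machines, in which colliding requests are all
lost~\cite{gmr,mpr}. Czumaj et al.~\cite{cms95} also showed a lower bound of
$\Omega(\log\log\log n/\log\log\log\log n)$ for a class including all simulations
known at the time. That bound concerns the time to complete a single step, and our
simulation avoids it by overlapping steps. Their upper bound also covers
concurrent access, which ours does not. We are not aware of a later improvement
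for either kind of PRAM.

\begin{table}[t]
\caption{Time to simulate $T$ steps of an $n$-processor EREW PRAM with polynomial
memory on $n$ processors and $n$ modules.}\label{tab}
\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
simulation & randomized & step by step & time\\ \hline\hline
majorities \cite{uw} & no & yes & $\BO(T\log n\,(\log\log n)^2)$\\
one hash function, cf.~\cite{mv,klm} & yes & yes & $\BO(T\log n/\log\log n)$\\
several hash functions \cite{klm,dm} & yes & yes & $\BO(T\log\log n)$\\
more redundancy \cite{mss} & yes & yes & $\BO(T\log\log n/\log\log\log n)$\\
Czumaj et al.\ \cite{cms95,cms00} & yes & yes & $\BO(T\log\log\log n\,\log^*n)$\\
Algorithm $\A$ & yes & no & $\BO(T+\log n)$\\ \hline
\end{tabular}
\end{center}
\end{table}

Computing ahead and cancelling wrong messages afterwards is the idea of
Jefferson's Time Warp~\cite{jefferson}, and keeping one version of a cell per
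logical time goes back to Reed~\cite{reed}. Lubachevsky, Weiss, and
Shwartz~\cite{lws} analyze cascades of rollbacks in a stochastic model. Kedem et
al.~\cite{kprs} use tentative execution to tolerate processor faults on a machine
that already has a shared memory. In our setting the delays are generated by the
simulated accesses themselves, including the wrong ones. Our contribution is to
control this feedback for arbitrary programs.

Our two subroutines are variants of known techniques, which we prove in the form
we need. One implements priorities by helper processors, cf.~\cite{cdhr}. As
in~\cite{lw} and the PRAM algorithms discussed there, it gives more resources to
the rarer, older requests. The other is a simple case of constant-time approximate
summation~\cite{gmv}.

Section~\ref{sec:prelim} collects probabilistic tools. Section~\ref{sec:model}
states the problem and provides the subroutines. Section~\ref{sec:spec} describes
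speculative execution independently of the machine, and Section~\ref{sec:algo}
implements it and proves the main theorem.

\section{Preliminary Statements}\label{sec:prelim}

We fix a constant $c\geq 1$ such that memory size and running time of the PRAM are
at most $n^c$, and we assume that $n$ is sufficiently large.

\begin{definition}[With high probability]
An event holds \emph{w.h.p.} if, for any prescribed constant $c'$, the constants
of the algorithm can be chosen such that it fails with probability
$\BO(n^{-c'})$.
\end{definition}

We take union bounds over polynomially many such events without comment. We set
\[
\lambda:=2^{14},\qquad H:=4\lambda,\qquad \kappa:=5c,\qquad
A:=\lfloor\log_\lambda(Hn)\rfloor\in\Theta(\log n).
\]
The constant $d$ is sufficiently large in terms of $c$ and $c'$, and the constant
$K$ is sufficiently large in terms of $d$. By $M$ we denote the smallest power of
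two that is at least $Kn$. No attempt is made to optimize constants.

\begin{theorem}[Chernoff; Paley and Zygmund]\label{thm:tails}\
\begin{itemize}
\item[(i)] If $X$ is a sum of independent Bernoulli variables and $E[X]=\mu$, then
$P[X\leq\mu/2]\leq e^{-\mu/8}$, and $P[X\geq s]\leq e^{-s/6}$ for $s\geq2\mu$. The
first bound also holds with $\mu=\gamma N$ for $N$ Bernoulli variables each of
which is $1$ with probability at least $\gamma$ given the previous ones.
\item[(ii)] If $Y\geq0$ and $0<E[Y^2]<\infty$, then
$P[Y\geq E[Y]/2]\geq E[Y]^2/(4E[Y^2])$.
\end{itemize}
\end{theorem}

\begin{theorem}[Uniform hashing, Aum\"uller, Dietzfelbinger, and
Woelfel~\cite{adw}]\label{thm:hash}
Let $U$ be a finite set, $R$ a finite abelian group, and $c'$ a constant. There is
a random function $h:U\to R$ with the following properties. It is given by
$\BO(1)$ pairwise independent functions and by tables with $\BO(n)$ independent
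uniform entries in total. It is evaluated by $\BO(1)$ evaluations of these
functions, table lookups, and additions. For every $X\subseteq U$ of size $n$,
there is an event of probability $1-\BO(n^{-c'})$ conditioned on which the values
$h(x)$, $x\in X$, are independent and uniform.
\end{theorem}

Data will be stored on \emph{hosts}, which form $d$ groups of $M$ hosts each. A
\emph{tuple} consists of one host from each group.

\begin{definition}[Expansion]
A family of $s$ tuples \emph{expands} if it contains at least $39ds/40$ distinct
hosts. A sequence of tuples is \emph{well spread} if, for every $1\leq s\leq Hn$,
any $s$ of its first $Hn\,(Hn/s)^\kappa$ members expand.
\end{definition}

\begin{lemma}\label{lem:spread}
A sequence of independent uniform tuples is well spread w.h.p.
\end{lemma}
\begin{proof}
Reveal the $ds$ hosts of $s$ fixed members one by one. Each repeats an earlier
host with probability at most $s/(Kn)$, so the members fail to expand with
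probability at most $2^{ds}(s/(Kn))^{ds/40}$. With $y:=s/(Hn)\leq1$, there are at
most $(e\,y^{-\kappa-1})^s$ choices of the members. For $d\geq40(\kappa+1+c')$ and
$K\geq2^{80}H$, the product of these two bounds is
\[
\left(e\,2^d(H/K)^{d/40}\,y^{d/40-\kappa-1}\right)^s\leq 2^{-s}y^{c'}.
\]
The sum over all $s$ is $\BO(n^{-c'})$.
\end{proof}

\section{Simulating Shared Memory}\label{sec:model}

\subsection{Model}

Words have $\Theta(\log n)$ bits. The usual word operations, and drawing a uniform
integer from a polynomial range, take constant time. All memories have polynomial
address space and are initially zero.

The \emph{PRAM} has $n$ processors and $m$ \emph{cells}. The \emph{state} of a
processor consists of $\BO(1)$ words, among them its index. In step $t$, processor
$i$ in state $s$ reads the content $v$ of the cell $\addr(s)$ and the word
$r(i,t)$ of its private \emph{tape}. It computes $(s',v'):=f(s,v,r(i,t))$, writes
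$v'$ to the same cell, and enters state $s'$. The functions $\addr$ and $f$ are
defined on all arguments and computable in constant time. This normal form costs a
constant factor only: local memory is regarded as part of the shared memory, and
an idle processor accesses a cell of its own. The tapes hold the input and, for a
randomized program, its coins. We call the resulting computation the \emph{true
run}, and we write $X_t$ for the set of cells it accesses in step $t$. The EREW
condition is that $|X_t|=n$ for all $t$. It is required of the true run only.

The \emph{DMM} has $n$ synchronous \emph{nodes}. Each node has a private memory,
its module, and a \emph{window} holding one word. In one time unit, a node
executes a local instruction, or it reads or writes one window of its choice. All
readers of a window obtain its content, and among several writers an arbitrary one
succeeds. This is the DMM with the \textsc{arbitrary} rule that is used
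in~\cite{klm,mss,cms00}. Write conflicts may be resolved by an adversary who knows
all random choices made so far.

\begin{problem}[Shared Memory Simulation]\label{prob}
An EREW program, initial states, and tapes are fixed, with $m,T\leq n^c$. Every
node knows the program and $T$, and node $i$ holds the initial state and the tape
of processor $i$. The goal is that node $i$ obtains the state of processor $i$
after step $T$, in as little time as possible.
\end{problem}

With constant overhead, a node can run $\BO(1)$ \emph{threads} and can expose
$\BO(1)$ words through its window in turn. We may therefore assume $\BO(n)$
threads and $\BO(n)$ shared \emph{registers} that permit concurrent reads and
arbitrary concurrent writes. In particular, broadcasting a word and computing an
AND or an OR take constant time. Each host is a thread, and each node runs at
least one host of every group. Threads compute their roles once, in time
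$\BO(\log n)$. The function of Theorem~\ref{thm:hash}, from cells to tuples, fits
into the registers, where it can be drawn and evaluated in constant time.

\subsection{Two Subroutines}

A \emph{request} names a host and has an \emph{age} in $\{0,\ldots,A\}$. It is
\emph{unopposed} if no other request of the same or a larger age names that host.

\begin{lemma}\label{lem:arb}
Suppose that there are at most $dHn\lambda^{-a}$ requests of each age $a$, each
held by a thread. In constant time, requests can be granted such that each host
grants at most one, and each unopposed request is granted with probability at
least $1-1/(20d)$.
\end{lemma}
\begin{proof}
For each age $a$, we provide $s_a:=M/2^a$ \emph{teams}, each with one mailbox and
$a$ threads, and an array of $s_a$ flags. This takes $\BO(n)$ threads and
registers. We clear the mailboxes and flags, and we draw fresh pairwise
independent functions $\varphi_a$ from the hosts to $\{1,\ldots,s_a\}$.

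A request of age $a$ for host $v$ writes itself into the mailbox of a random team
of age $a$, and it gives up if another request wins. If it wins, the team sets
flag $\varphi_b(v)$ of array $b$ for all $b<a$ in parallel. Next, the request
gives up if flag $\varphi_a(v)$ of array $a$ is set. The remaining requests write
themselves to their hosts, and each host grants the one it receives.

An unopposed request that wins a team makes all other requests for its host give
up. Hence it is granted unless another request picks the same team, or an older
request for a different host sets its flag. The probability of this is at most
$s_a^{-1}\sum_{b\geq a}dHn\lambda^{-b}\leq 2dH/K\leq1/(20d)$.
\end{proof}

\begin{lemma}\label{lem:test}
Suppose that $\BO(n)$ threads hold nonnegative integers with sum $\Phi\leq Hn$.
There is a constant-time test that answers ``high'' w.h.p.\ if $\Phi\geq n$, and
``low'' with probability at least $1/2$ if $\Phi\leq n/100$.
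\end{lemma}
\begin{proof}
Let $u:=\lceil n^{0.9}\rceil$. A thread holding $w$ is sampled with probability
$\min\{1,w/u\}$ and then takes the value $w':=\max\{w,u\}$. The sum $W$ of the
sampled values has mean $\Phi$. By Chernoff's bound, w.h.p.\ there are
$\BO(n^{0.1})$ samples. If $\Phi\geq n$, then $W\geq n/2$ w.h.p.: either the
numbers $w\geq u$, which are always sampled, contribute $n/2$, or the others
contribute $n/2$ in expectation, and hence at least half their mean w.h.p.

We use a cleared bit array with $\lceil n^{0.2}\rceil$ rows and
$\lceil\log_2 n\rceil$ columns, and $\lceil\sqrt n\,\rceil$ teams with one thread
per entry. Each sample claims a random team, and it retries up to a constant
number of times if that team goes to another sample. An attempt fails with
probability $\BO(n^{-0.4})$, so w.h.p.\ every sample obtains a team. Each thread
of this team sets its entry with probability $\min\{1,6w'/n\}$. The answer is
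``high'' if and only if some row is completely set.

Given the samples and their teams, the entries are independent. If $W\geq n/2$, an
entry is set with probability at least $1-e^{-3}>0.95$. A row is then complete
with probability at least $n^{-0.1}$, so w.h.p.\ some row is. If $\Phi\leq n/100$,
then $W\leq n/12$ with probability at least $0.88$. In that case each entry is set
with probability at most $1/2$, and a complete row exists with probability
$\BO(n^{-0.8})$.
\end{proof}

\section{Speculative Execution}\label{sec:spec}

In this section we ignore where data is stored. We describe a system of messages
that may be delivered in any order, and we bound its deviation from the true run
in terms of the undelivered messages.

\subsection{Definitions}

For some pairs of a cell $x$ and a step $t\in\{1,\ldots,T\}$ there is a
\emph{slot} $(x,t)$. Slots are created on demand and never deleted. The
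\emph{predecessor} and \emph{successor} of $(x,t)$ are the nearest existing slots
of $x$ with a smaller and a larger step, respectively.

A slot has an \emph{input}, which is the supposed content of $x$ before step $t$.
It may also have a \emph{guest}, which is the state of a processor supposed to
access $x$ in step $t$. Without a guest, the \emph{output} of the slot equals its
input. With input $v$ and a guest $s$ of index $i$, let
$(s',v')=f(s,v,r(i,t))$. Then the output is $v'$, and the slot makes the
\emph{offer} $s'$ for step $t+1$. An offer is \emph{seated} once it has become the
guest of a slot. The slot making the offer records that slot as its
\emph{destination}. The $n$ initial states count as permanent offers for step $1$.

Every message is addressed to a pair $(x,t)$, and $t$ is called its step.
Initially there are no slots, and for each initial state $s$ the message $\Ent(s)$
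to $(\addr(s),1)$ is pending. To \emph{deliver} a message to $w=(x,t)$, we remove
it and act according to its type.
\begin{itemize}
\item $\Val(v)$: The input of $w$ becomes $v$.
\item $\Lea$: The guest of $w$ is removed.
\item $\Ent(s)$: This message cannot be delivered while $w$ has a guest. If $w$
does not exist, it is created. In this case its input is the output of its
predecessor, or $0$ if there is none, and any pending \Val\ message sent by the
predecessor is deleted. Then $s$ becomes the guest of $w$, and the sender (if
$t>1$) records $w$ as its destination.
\end{itemize}
In all three cases, the delivery ends by \emph{refreshing} $w$:
\begin{enumerate}
\item Delete the pending \Val\ and \Ent\ messages sent by $w$, if any.
\item If $w$ has a destination, send \Lea\ to it and forget it.
\item If $w$ has a successor, send it the output of $w$ in a \Val\ message.
\item If $w$ has a guest and thus an offer $s'$, send $\Ent(s')$ to
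$(\addr(s'),t+1)$.
\end{enumerate}
A refresh always replaces the old offer by a new one, even if the two states are
equal. Note that a delivery creates at most three messages, all of a larger step.

\begin{lemma}\label{lem:inv}
After any sequence of deliveries, the following holds.
\begin{itemize}
\item[(i)] At most one \Val\ message to a slot is pending. If there is one, it was
sent by the predecessor and carries its output. If there is none, the input of the
slot is the output of its predecessor, or $0$ if it has no predecessor.
\item[(ii)] The pending \Ent\ messages correspond one to one to the current offers
that are not seated. The pending \Lea\ messages correspond one to one to the
guests that are not current seated offers.
\end{itemize}
\end{lemma}
\begin{proof}
Both statements hold initially. Delivering a \Val\ or \Lea\ message performs the
change for which it was pending. A new slot has the required input, and its
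refresh sends its successor a \Val\ message in place of the deleted one, if any.
An \Ent\ message is only delivered to a slot without a guest, hence without a
pending \Lea, and it seats its offer there. Finally, outputs and offers change
only at the slot that is refreshed. The refresh replaces its \Val\ message,
withdraws the old offer by deleting the \Ent\ or by sending a \Lea, and sends the
new offer.
\end{proof}

\subsection{The Spread of Errors}

Fix the configuration after some sequence of deliveries, and let $N_t$ be the
number of pending messages of step $t$.

\begin{definition}[Dirty Cells]
Let $\D_0:=\emptyset$. An offer for step $t$ is \emph{stray} if it is made by a
slot $(y,t-1)$ with $y\in\D_{t-1}$. For $1\leq t\leq T$, the set $\D_t$ consists of
\begin{itemize}
\item the cells in $\D_{t-1}$,
\item the cells of the pending messages of step $t$,
\item the cells $\addr(s)$ of the stray offers $s$ for step $t$, and
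\item the cells accessed in step $t$ of the true run by processors that accessed a
cell of $\D_{t-1}$ in step $t-1$ of the true run.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:dirty}
For all $t\in\{0,\ldots,T\}$, the following holds.
\begin{itemize}
\item[(i)] $|\D_t|\leq\sum_{\tau\leq t}3^{t-\tau}N_\tau$.
\item[(ii)] Let $x\notin\D_t$. The output of the last slot of $x$ of step at most
$t$ (or $0$ if there is none) is the true content of $x$ after step $t$. For
$t\geq1$, there is a guest at $(x,t)$ if and only if $x\in X_t$. In this case the
offer of $(x,t)$ is the true state of the accessing processor after step $t$.
\item[(iii)] The offers for step $t+1$ that are not stray are true states of
distinct processors after step $t$.
\end{itemize}
\end{lemma}
\begin{proof}
A slot makes at most one offer, and in the true run at most one processor accesses
a cell in a given step. Hence $|\D_t|\leq3|\D_{t-1}|+N_t$, which gives $(i)$.

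Statements $(ii)$ and $(iii)$ are clear for $t=0$. Assume them for $t-1$, and let
$x\notin\D_t$. No offer for step $t$ with address $x$ is stray. By $(iii)$ and
exclusiveness, the only such offer can be the true state of the processor
accessing $x$ in step $t$. Conversely, if there is such a processor, then either
$t=1$ or its cell in step $t-1$ is not in $\D_{t-1}$, so this offer is indeed
made. No message to $(x,t)$ is pending. By Lemma~\ref{lem:inv}, the offer is
therefore seated if it exists, and there is no guest otherwise. As
$x\notin\D_{t-1}$, the same lemma shows that the input of $(x,t)$, if this slot
exists, is the true content of $x$ after step $t-1$. This proves $(ii)$. Statement
$(iii)$ follows because distinct cells are accessed by distinct processors.
\end{proof}

We next single out the messages whose progress we will guarantee. The algorithm
does not know which ones they are.

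\begin{definition}[Good Messages]
All \Val\ and \Lea\ messages are \emph{good}. An \Ent\ message to $(x,t)$,
$t\leq T$, is \emph{good} if $x\notin\D_{t-1}$, no stray offer for step $t$ has
address $x$, and no \Lea\ message to $(x,t)$ is pending. Otherwise it is
\emph{bad}.
\end{definition}

\begin{lemma}\label{lem:good}
Let $L$ be the number of pending \Lea\ messages of step $t\leq T$.
\begin{itemize}
\item[(i)] At most $L+3|\D_{t-1}|$ messages of step $t$ are bad.
\item[(ii)] The good \Ent\ messages of step $t$ belong to distinct processors, are
addressed to distinct cells of $X_t$, and can be delivered.
\item[(iii)] If a good \Ent\ message is addressed to $(x,t)$ and the predecessor
is $(x,\tau)$, then $t$ is the first step after $\tau$ in which the true run
accesses $x$.
\end{itemize}
\end{lemma}
\begin{proof}
At most $|\D_{t-1}|$ offers for step $t$ are stray. The others have distinct
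addresses in $X_t$ by Lemma~\ref{lem:dirty}, and the definition excludes at most
$L+2|\D_{t-1}|$ addresses. This gives $(i)$ and the first two claims of $(ii)$. A
guest at the target of a good \Ent\ message would be a second current offer with
the same address or would have a pending \Lea. Both are impossible.

For $(iii)$, suppose that the true run accesses $x$ in a step $t'<t$. Then
$x\notin\D_{t'}$, because $\D_{t'}\subseteq\D_{t-1}$. By Lemma~\ref{lem:dirty} the
slot $(x,t')$ exists, so $t'\leq\tau$.
\end{proof}

\section{A Constant-Slowdown Solution}\label{sec:algo}

\subsection{Algorithm}

Pending messages are kept in a \emph{pool} of $Kn$ \emph{places} in the shared
registers, with one thread per place. All other data is kept in three kinds of
\emph{objects}, each stored on the hosts of a tuple.
\begin{itemize}
\item \emph{Slots.} Every \Ent\ message draws a fresh uniform tuple when it is
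sent, and it keeps this tuple however long it is pending. If it creates a slot,
the slot is stored on this tuple. The fields of a slot are its input, its guest
with the corresponding tape word, its destination, its successor, and the places
of its last \Val\ and \Ent\ messages. Messages name their sender, and references
to existing slots include their tuples.
\item \emph{Directories.} The directory of $x$ lists the steps and tuples of the
slots of $x$. It is stored on $h(x)$, where $h$ is drawn once according to
Theorem~\ref{thm:hash}.
\item \emph{Tapes.} The tape of processor $i$ is served by a fixed tuple of hosts
run by node $i$.
\end{itemize}
To \emph{acquire} an object, a message sends requests to its $d$ hosts by means of
Lemma~\ref{lem:arb}. It succeeds if more than $d/2$ of them are granted. It then
reads from, and later writes to, the granting hosts.

The algorithm maintains a \emph{front} $F$, initially $1$. The rounds with the
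same value of $F$ form an \emph{epoch}. A pending message of step $t$ is
\emph{open} if $t\leq\min\{F,T\}$. Its \emph{age}, which is also the age of its
requests, is $F-t$, and its \emph{weight} is $\lambda^{F-t}$. We denote the total
weight of the open messages by $\Phi$.

In the $j$-th round of an epoch, Algorithm $\A$ sets
$q:=\min\{\lceil\sqrt j\,\rceil+1,\lfloor n^{1/4}\rfloor\}$ and does the
following.
\begin{enumerate}
\item Each open message of age $a$ independently becomes \emph{awake} with
probability $p_a:=\min\{1,\lambda^{a/2}/q\}$. One of the three message types is
drawn uniformly and broadcast. The awake messages of this type are \emph{active}.
\item Each active message tries to reserve three random places of the pool. It
drops out of the round unless it wins three distinct empty places.
\item In five consecutive \emph{phases}, an active \Ent\ message to $(x,t)$
acquires
\begin{itemize}
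\item[(a)] the directory of $x$, from which it learns whether $(x,t)$ exists, as
well as its predecessor and successor;
\item[(b)] the slot $(x,t)$, using its own tuple if the slot does not exist;
\item[(c)] the predecessor, if there is one and $(x,t)$ does not exist;
\item[(d)] its sender, if $t>1$;
\item[(e)] the tape of its processor.
\end{itemize}
It drops out if an acquisition fails or if $(x,t)$ has a guest. An active \Val\ or
\Lea\ message only acquires its target, in phase (b), and drops out if this fails.
\item The active messages that have not dropped out are delivered. New messages
are put into the reserved places.
\item The test of Lemma~\ref{lem:test} is applied to $\Phi$. If it answers
``low'', $F$ is increased by one.
\item If $F\geq T$ and no message is open, each pending \Ent\ message hands its
state to the node of its processor, and the algorithm terminates.
\end{enumerate}
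We say that the test \emph{errs} if it answers ``low'' although $\Phi\geq n$.

\subsection{Proof}

We first verify that $\A$ implements the process of Section~\ref{sec:spec}.

\begin{lemma}\label{lem:faithful}
A round that starts with $\Phi\leq Hn$ can be executed in constant time. Its
effect on slots and messages is that of a sequence of deliveries.
\end{lemma}
\begin{proof}
There are at most $Hn\lambda^{-a}$ open messages of age $a$. Hence all ages are at
most $A$, and Lemma~\ref{lem:arb} applies. Each host serves at most five messages
in the round.

Every field of a slot is written with the global number of the round as a time
stamp, and in a round all reads precede all writes. Any two majorities of a tuple
intersect, so the most recent value that a message reads is the current one.
Similarly, a new slot is entered at a majority of the hosts of its directory. Each
granting host reports its entry for step $t$ and its nearest entries on both
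sides, so the correct answers are among the reports.

A host finds these entries in constant time as follows. It keeps the tuples in an
array indexed by $(x,t)$. Divide the steps into blocks of length $A+1$. For each
$x$, the host also keeps the indices and bitmaps of the last three blocks in which
it has entries. Queries and insertions have $t\geq F-A$, and all entries have step
at most $F$. So at most one nonempty block follows the block of $t$, and the three
bitmaps suffice. Bitmaps are searched using a table of size $2^{A+1}\leq n$, which
is set up in the registers in time $\BO(\log n)$.

It remains to check that simultaneous deliveries do not interfere. We first remove
all delivered messages from the pool, then perform the deletions, and then insert
the new messages. For a deletion, we check that the recorded place still holds a
message of the right sender and type.

If the type is \Val\ or \Lea, the targets are distinct by Lemma~\ref{lem:inv}, and
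a delivery accesses no slot other than its target. The result is that of
delivering the messages in order of decreasing step.

If the type is \Ent, the delivered messages have distinct cells, since each has
acquired its directory in phase (a). Apart from recording the destination of its
sender, a delivery only accesses slots of its own cell; this includes updating the
successor fields. The sender of a pending \Ent\ message has a guest, so it is not
the target of a delivery in this round. Hence no other delivery uses its
destination or deletes its \Ent\ message, and the deliveries commute.
\end{proof}

\begin{lemma}\label{lem:bounds}
As long as the test has not erred, the following holds.
\begin{itemize}
\item[(i)] We have $\Phi\leq Hn$, and delivering a message of weight $w$ decreases
$\Phi$ by at least $w/2$.
\item[(ii)] For each $t$, at most $Hn$ \Ent\ messages of step $t$ have been sent
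in total.
\item[(iii)] The pool contains at most $2Hn$ messages.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on the rounds, so that Lemma~\ref{lem:faithful} applies. A
delivery removes weight $w$ and adds at most $3w/\lambda$. Initially $\Phi=n$.
When the front moves from $F$ to $F+1$, we have $\Phi<n$. If $F<T$, the messages
of step $F+1$ become open. No slot of this step exists yet, so these are \Ent\
messages, one per offer. By Lemma~\ref{lem:dirty}, their number is at most
$n+|\D_F|\leq n+\Phi<2n$. Thus each epoch starts with
$\Phi\leq(\lambda+2)n\leq Hn$, proving $(i)$.

Statement $(ii)$ is clear for step $1$. An \Ent\ message of step $t+1$ is sent
only by a delivery of step $t\leq T$, at most one per delivery. No such delivery
occurs before the front reaches $t$. At that moment,
$\sum_{\tau\leq t}\lambda^{t-\tau}N_\tau=\Phi\leq Hn$. This sum never increases
afterwards, and it decreases by at least one with each delivery of step $t$. This
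proves $(ii)$.

All messages that are not open are \Ent\ messages of step $\min\{F,T\}+1$. So
$(iii)$ follows from $(i)$ and $(ii)$.
\end{proof}

For each $t\leq T$, we consider three sequences of tuples. The last two grow
during the execution, in the order in which messages are sent; ties are broken by
place.
\begin{itemize}
\item $\HH_t$ consists of the tuples $h(x)$, $x\in X_t$.
\item $\EE_t$ consists of the tuples of the \Ent\ messages of step $t$.
\item $\UU_t$ consists of the tuples of the \Ent\ messages to all pairs $(x,\tau)$
for which $t$ is the first step after $\tau$ in which the true run accesses $x$.
\end{itemize}
We call a round \emph{sound} if, at its start, the test has not erred and all of
these sequences are well spread.

\begin{lemma}\label{lem:sound}
W.h.p., all of the first $n^{c+1}$ rounds are sound.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:test} and~\ref{lem:bounds}, w.h.p.\ the test does not err in
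these rounds. The set $X_t$ is fixed in advance, so Theorem~\ref{thm:hash} and
Lemma~\ref{lem:spread} apply to $\HH_t$. Whether a message contributes to $\EE_t$
or to $\UU_t$ depends only on the pair it is addressed to, and this pair is
determined before its tuple is drawn. Hence each of these sequences, padded with
fresh tuples, consists of independent uniform tuples. Lemma~\ref{lem:spread}
applies to it, and every prefix of a well spread sequence is well spread.
\end{proof}

The sequences $\HH_t$ and $\EE_t$ have length at most $Hn$, so in a sound round
all their subfamilies expand. In contrast, $\UU_t$ can be long, since wrong
accesses of many earlier steps may hit the cells of $X_t$. Then only its small
subfamilies are known to expand. This is why $\A$ wakes fewer messages the longer
an epoch lasts. We call a sound round \emph{regular} if, at its start,
\begin{equation}\label{eq:regular}
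|\UU_t|\leq Hn\left(q\lambda^{(F-t)/2}/2\right)^\kappa
\qquad\text{for all }t\leq\min\{F,T\}.
\end{equation}

\begin{lemma}\label{lem:regular}
At most $8T$ sound rounds are not regular.
\end{lemma}
\begin{proof}
Let $b_tHn$ be the largest length of $\UU_t$ at the start of a sound round. A
message contributes to at most one $\UU_t$, and only if its step is less than $T$.
So $\sum_t b_t\leq T$ by Lemma~\ref{lem:bounds}.

If $q=\lfloor n^{1/4}\rfloor$, then \eqref{eq:regular} holds because
$(q/2)^\kappa\geq n^c\geq T$. Otherwise $q^2\geq j$. Since $q\geq2$ and
$\kappa\geq2$, a violation of \eqref{eq:regular} for step $t$ then implies
$j<4b_t\lambda^{t-F}$. Summing over the epochs, the number of such rounds is at
most $\sum_t\sum_{F\geq t}4b_t\lambda^{t-F}\leq8T$.
\end{proof}

The next lemma shows that good messages get through, except for a number
proportional to that of the older and the bad ones. It does not matter where the
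latter are addressed.

\begin{lemma}\label{lem:service}
Consider a regular round and a step $t\leq\min\{F,T\}$, and condition on the set
of active messages. Let $S$ be the set of good active messages of step $t$, and
let $B$ be the number of other active messages of step at most $t$. If
\[
|S|\leq s_t:=\frac{2Hn}{q\lambda^{(F-t)/2}},
\]
then in expectation at least $|S|/4-5B$ messages of $S$ are delivered.
\end{lemma}
\begin{proof}
The configuration at the start of the round determines which tuple, if any, an
active message needs in each phase. We claim that in each phase the tuples needed
by $S$ expand. By Lemmas~\ref{lem:inv} and~\ref{lem:good}, they are distinct
members of $\HH_t$ in phase (a), of $\EE_t$ in phase (b), of $\UU_t$ in phase (c),
and of $\EE_{t-1}$ in phase (d). In phase (e) they are disjoint. Only phase (c)
needs a further argument. There, \eqref{eq:regular} says that
$|\UU_t|\leq Hn(Hn/s_t)^\kappa$, and $|S|\leq s_t\leq Hn$, so the claim holds
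because $\UU_t$ is well spread.

Fix a phase. Call a pair of a message in $S$ and a host it needs \emph{contested}
if another active message of step at most $t$ needs the same host in this phase.
If $k$ pairs contain at least $39k/40$ distinct hosts, then at most $k/20$ of them
share their host with another pair. Among the remaining pairs, which have distinct
hosts, the $B$ other messages contest at most $dB$. So at most $d|S|/20+dB$ pairs
are contested, and at most $|S|/10+2B$ messages of $S$ have $d/2$ or more
contested hosts.

Discarding these messages for all five phases leaves at least $|S|/2-10B$
messages. Consider one of them. By Lemma~\ref{lem:bounds}, at most $2Hn$ places
are occupied and at most $3Hn$ are picked, so its reservation fails with
probability at most $15H/K\leq1/4$. In each phase in which it takes part, more
than $d/2$ of its requests are unopposed. By Lemma~\ref{lem:arb}, all of these are
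granted with probability at least $1-1/20$, whatever happened before. By
Lemma~\ref{lem:good}, it does not drop out because of a guest. Hence it is
delivered with probability at least $1-1/4-5/20=1/2$.
\end{proof}

\begin{lemma}\label{lem:progress}
Given any history leading to a regular round, with probability at least
$\gamma:=10^{-7}$ this round ends its epoch or decreases $\Phi$ by at least
$n/(4\cdot10^5q)$.
\end{lemma}
\begin{proof}
All quantities refer to the start of the round. If $\Phi\leq n/100$, the epoch
ends with probability at least $1/2$ by Lemma~\ref{lem:test}. So let $\Phi>n/100$.
Let $Z$ be the total weight of the awake messages and $Y\leq Z$ that of the
delivered ones. With $p(t):=p_{F-t}\geq1/q$, we have
\[
E[Z]=\sum_t\lambda^{F-t}p(t)N_t\geq\frac{n}{100q},
\]
where sums over $t$ range over the steps with open messages.

Fix such a step $t$, and write $p:=p(t)$ and $a:=F-t$. Recall that
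$N_t\leq Hn\lambda^{-a}$. If $p=1$, then $\lambda^{a/2}\geq q$ and thus
$N_t\leq s_t$. If $p<1$, then $pN_t\leq s_t/2$ and $s_t\geq2Hn/q^2\geq\sqrt n$. So
the hypothesis of Lemma~\ref{lem:service} fails with probability at most
$e^{-\sqrt n/6}$. Since $\Phi\leq Hn$, this changes our bound on $E[Y]$ by $o(1)$
only, and we omit these error terms until the end.

Let $V$, $L$, $G$, and $J$ count the \Val, \Lea, good \Ent, and bad \Ent\ messages
of step $t$. Set $D:=|\D_{t-1}|$ and
\[
Q_t:=\sum_{\tau<t}3^{t-1-\tau}p(\tau)N_\tau.
\]
In expectation, at most $Q_t$ messages of steps less than $t$ are awake. Moreover,
$pD\leq Q_t$ by Lemma~\ref{lem:dirty}, because $p\leq p(\tau)$ for $\tau<t$. By
Lemma~\ref{lem:service}, the expected number of deliveries of step $t$, given the
type, is at least
\[
\frac{pV}{4}-5Q_t,\qquad \frac{pL}{4}-5Q_t,\qquad\text{and}\qquad
\frac{pG}{4}-5pJ-5Q_t,
\]
respectively. As this number is nonnegative, the third bound remains valid when
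multiplied by $1/40$. Lemma~\ref{lem:good} gives $J\leq L+3D$, and therefore
$N_t\leq V+2L+G+3D$. Hence the expected number $y_t$ of deliveries of step $t$
satisfies
\begin{align*}
3y_t&\geq p\left(\frac V4+\frac L4+\frac G{160}-\frac J8\right)-11Q_t\\
&\geq p\left(\frac V4+\frac L8+\frac G{160}-\frac{3D}8\right)-11Q_t
\;\geq\;\frac{pN_t}{160}-pD-11Q_t\;\geq\;\frac{pN_t}{160}-12Q_t.
\end{align*}
Exchanging the order of summation yields
\[
\sum_t\lambda^{F-t}Q_t\leq E[Z]\sum_{k\geq1}3^{k-1}\lambda^{-k}
=\frac{E[Z]}{\lambda-3}.
\]
Consequently,
\[
E[Y]=\sum_t\lambda^{F-t}y_t
\geq\left(\frac1{480}-\frac4{\lambda-3}\right)E[Z]-o(1)\geq\frac{E[Z]}{1000}.
\]

Only messages with $p_a<1$ contribute to the variance of $Z$, and their weights
are less than $q^2$. Since $q^3\leq n/100$, the variance is at most
$q^2E[Z]\leq E[Z]^2$. Thus $E[Y^2]\leq E[Z^2]\leq2E[Z]^2$. By
Theorem~\ref{thm:tails}$(ii)$, with probability at least $1/(8\cdot10^6)$ we have
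$Y\geq E[Z]/2000\geq n/(2\cdot10^5q)$. By Lemma~\ref{lem:bounds}, the deliveries
decrease $\Phi$ by at least $Y/2$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
W.h.p., Algorithm $\A$ solves Problem~\ref{prob} in time $\BO(T+\log n)$.
\end{theorem}
\begin{proof}
Initialization takes time $\BO(\log n)$. Let $R:=C(T+A)$ for a sufficiently large
integer constant $C$. By Lemma~\ref{lem:sound}, w.h.p.\ all rounds among the first
$R$ are sound. They then take constant time each by Lemma~\ref{lem:faithful}.

Suppose that the algorithm terminates in such a round. Then no message of step at
most $T$ is pending, so $\D_T=\emptyset$. By Lemmas~\ref{lem:inv}
and~\ref{lem:dirty}, the pending \Ent\ messages carry exactly the $n$ true final
states. Moreover, the last slot of each accessed cell outputs its true final
content. It remains to show that $R$ rounds suffice.

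A sound round has $F\leq T+A$. Otherwise an open message would have weight at
least $\lambda^{A+1}>Hn$, so there would be none, and the algorithm would already
have terminated.

Call a round \emph{successful} if it is regular and the event of
Lemma~\ref{lem:progress} occurs. In the first $\ell$ rounds of an epoch we have
$q\leq3\sqrt\ell$. Within the epoch, $\Phi$ starts at no more than $Hn$ and does
not increase. Hence only $\BO(\sqrt\ell)$ of these rounds are successful. By the
Cauchy--Schwarz inequality, the first $R$ rounds contain
$\BO(\sqrt{R(T+A)})=\BO(R/\sqrt C)$ successful ones, where the hidden constant
does not depend on $C$.

Now mark each $k\in\{1,\ldots,R\}$ for which the $k$-th round is successful, is
not regular, or does not take place. By Lemma~\ref{lem:progress}, each $k$ is
marked with probability at least $\gamma$ given the past. As
$R\geq CA\in\Omega(C\log n)$, Theorem~\ref{thm:tails}$(i)$ shows that w.h.p.\ at
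least $\gamma R/2$ indices are marked. If all $R$ rounds take place and are sound,
Lemma~\ref{lem:regular} then gives
\[
\gamma R/2\leq 8T+\BO(R/\sqrt C)\leq\BO(R/\sqrt C),
\]
which is false for large $C$. So w.h.p.\ the algorithm terminates within $R$
rounds.
\end{proof}

\subsection{Generalizations}

Since no slackness is needed, the total work can be preserved for any number of
PRAM processors.

\begin{corollary}
Let $p\geq n$, $m$, and $T$ be polynomially bounded in $n$. Then $T$ steps of a
$p$-processor EREW PRAM with $m$ cells, whose initial states and tapes are spread
evenly over the nodes, can be simulated on an $n$-node DMM in time
$\BO(pT/n+\log n)$ w.h.p.
\end{corollary}
\begin{proof}
An $n$-processor EREW PRAM keeps the $p$ states in its memory, and each of its
processors serves at most $\lceil p/n\rceil$ of them in turn. The accesses of one
step go to distinct cells, so their order is irrelevant. This takes $\BO(pT/n)$
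steps, to which we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The modules are addressed sparsely, and $\A$ writes $\BO(n(T+\log n))$ words in
total. The bound on the time is amortized: we do not claim that each individual
step is completed in constant time.
\end{remark}

Two assumptions are essential to the proof. Lemma~\ref{lem:dirty} uses exclusive
access in the simulated program, since with concurrent reads one wrong cell can
mislead all processors at once. The subroutines and the common front use that a
window can be read by many nodes. We leave open whether constant slowdown is
possible for concurrent-access PRAMs, or on the optical machines
of~\cite{gmr,mpr}.

\begin{thebibliography}{99}\small

\bibitem{acmr} M.~Adler, S.~Chakrabarti, M.~Mitzenmacher, and L.~Rasmussen.
Parallel randomized load balancing. In \emph{Proc.\ STOC}, pages 238--247, 1995.

\bibitem{adw} M.~Aum\"uller, M.~Dietzfelbinger, and P.~Woelfel. Explicit and
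efficient hash families suffice for cuckoo hashing with a stash.
\emph{Algorithmica}, 70(3), 2014. arXiv:1204.4431, section ``Simulating Uniform
Hashing''.

\bibitem{cdhr} B.~S. Chlebus, K.~Diks, T.~Hagerup, and T.~Radzik. Efficient
simulations between concurrent-read concurrent-write PRAM models. In
\emph{Proc.\ MFCS}, 1988.

\bibitem{cdr} S.~Cook, C.~Dwork, and R.~Reischuk. Upper and lower time bounds for
parallel random access machines without simultaneous writes. \emph{SIAM J.\
Comput.}, 15(1), 1986.

\bibitem{cms95} A.~Czumaj, F.~Meyer auf der Heide, and V.~Stemann. Shared memory
simulations with triple-logarithmic delay. In \emph{Proc.\ ESA}, pages 46--59,
1995.

\bibitem{cms00} A.~Czumaj, F.~Meyer auf der Heide, and V.~Stemann. Contention
resolution in hashing based shared memory simulations. \emph{SIAM J.\ Comput.},
29(5):1703--1739, 2000.

\bibitem{dm} M.~Dietzfelbinger and F.~Meyer auf der Heide. Simple, efficient
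shared memory simulations. In \emph{Proc.\ SPAA}, 1993.

\bibitem{gmr} L.~A. Goldberg, Y.~Matias, and S.~Rao. An optical simulation of
shared memory. \emph{SIAM J.\ Comput.}, 28(5), 1999.

\bibitem{gmv} M.~T. Goodrich, Y.~Matias, and U.~Vishkin. Optimal parallel
approximation for prefix sums and integer sorting. In \emph{Proc.\ SODA}, 1994.

\bibitem{jefferson} D.~R. Jefferson. Virtual time. \emph{ACM Trans.\ Program.\
Lang.\ Syst.}, 7(3), 1985.

\bibitem{klm} R.~M. Karp, M.~Luby, and F.~Meyer auf der Heide. Efficient PRAM
simulation on a distributed memory machine. \emph{Algorithmica}, 16, 1996.

\bibitem{kprs} Z.~M. Kedem, K.~V. Palem, A.~Raghunathan, and P.~G. Spirakis.
Combining tentative and definite executions for very fast dependable parallel
computing. In \emph{Proc.\ STOC}, 1991.

\bibitem{lw} C.~Lenzen and R.~Wattenhofer. Tight bounds for parallel randomized
load balancing. arXiv:1102.5425, 2011.

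\bibitem{lws} B.~Lubachevsky, A.~Weiss, and A.~Shwartz. An analysis of
rollback-based simulation. \emph{ACM Trans.\ Model.\ Comput.\ Simul.}, 1(2), 1991.

\bibitem{mpr} P.~D. MacKenzie, C.~G. Plaxton, and R.~Rajaraman. On contention
resolution protocols and associated probabilistic phenomena. \emph{J.\ ACM},
45(2), 1998.

\bibitem{mv} K.~Mehlhorn and U.~Vishkin. Randomized and deterministic simulations
of PRAMs by parallel machines with restricted granularity of parallel memories.
\emph{Acta Informatica}, 21, 1984.

\bibitem{mss} F.~Meyer auf der Heide, C.~Scheideler, and V.~Stemann. Exploiting
storage redundancy to speed up randomized shared memory simulations.
\emph{Theoret.\ Comput.\ Sci.}, 162(2), 1996.

\bibitem{reed} D.~P. Reed. Implementing atomic actions on decentralized data.
\emph{ACM Trans.\ Comput.\ Syst.}, 1(1), 1983.

\bibitem{uw} E.~Upfal and A.~Wigderson. How to share memory in a distributed
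system. \emph{J.\ ACM}, 34(1), 1987.

\bibitem{valiant} L.~G. Valiant. A bridging model for parallel computation.
\emph{Commun.\ ACM}, 33(8), 1990.

\end{thebibliography}

\end{document}
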